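\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\LL}{\mathscr L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title[Products of Hecke eigenforms]
{Products of Hecke eigenforms and nonvanishing of triple product $L$-functions}
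\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that $L(1/2,f\times g\times h)\neq0$ for $100\%$ of the triples of level one Hecke eigenforms of weights $k$, $\ell$ and $k+\ell$. The result is unconditional, has a power saving, is uniform in $\ell\le k$, and needs no average over the weights. The proof is $2$-adic.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Central values of triple product $L$-functions connect the value distribution of modular forms with their multiplication.
Let $\Gamma=\SL_2(\mathbb Z)$. For even $k\ge12$, write $S_k$ for the space of cusp forms of weight $k$ on $\Gamma$ and $H_k$ for its basis of Hecke eigenforms. For $f\in H_k$ and $g\in H_\ell$ we expand
\begin{equation}\label{eqn:product}
  fg=\sum_{h\in H_{k+\ell}}c(f,g,h)\,h .
\end{equation}
The function $L(s,f\times g\times h)$ has degree $8$ and root number $+1$. By Harris and Kudla \cite{HK} and Watson \cite{Watson}, its central value is a positive multiple of $|c(f,g,h)|^2$. In particular
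\begin{equation}\label{eqn:Watson}
  L(1/2,f\times g\times h)=0\quad\Longleftrightarrow\quad c(f,g,h)=0 .
\end{equation}

When all forms are $L^2$-normalized, $\sum_h|c(f,g,h)|^2$ is the mixed $(2,2)$-moment of $f$ and $g$. Blomer, Khan, and Young \cite{BKY} bounded it by $(k\ell)^{1/6+\varepsilon}$. For $f=g$, Zenz \cite{Zenz} showed that it is bounded on the generalized Riemann Hypothesis (GRH). For $f\ne g$, Huang \cite{Huang1} evaluated it asymptotically on GRH and the Ramanujan conjecture.

More recently, Huang \cite{Huang2} obtained this asymptotic formula unconditionally when $\ell\le K^{3/4-\varepsilon}$, for every $g\in H_\ell$, almost all $k\in(K,2K]$ and almost all $f\in H_k$. He deduced that for such a pair there is \emph{at least one} $h$ with $L(1/2,f\times g\times h)\ne0$. In the level aspect, Feigon and Whitehouse \cite{FW} had also derived nonvanishing results from a first moment.

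\medskip

One expects almost all of these central values to be nonzero. Moment methods are not well suited to such a statement: even with a mollifier they normally stop at a positive proportion. In this paper we prove it by studying \eqref{eqn:product} $2$-adically.

\subsection{The nonvanishing}

There are $\asymp k^2\ell$ triples when $\ell\le k$. Our main result shows that almost none of them give a central zero.

\begin{theorem}\label{thm:main}
For all even $k\ge\ell\ge12$ we have
\[
 \#\{(f,g,h)\in H_k\times H_\ell\times H_{k+\ell}: L(1/2,f\times g\times h)=0\}\ll k^{2-1/100}\,\ell .
\]
\end{theorem}

When $\ell=o(k)$, the average over $g$ can be removed.

\begin{theorem}\label{thm:everyg}
For all even $k\ge\ell\ge12$ and every $g\in H_\ell$ we have
\[
 \#\{(f,h)\in H_k\times H_{k+\ell}: L(1/2,f\times g\times h)=0\}
 \ll_\varepsilon k^2\big(k^{-1/16+\varepsilon}+(\ell/k)^{1/4}\big).
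\]
\end{theorem}

\begin{remark}
The exponents have not been optimized. We do not prove that the exceptional sets are empty, and we do not treat forms $h$ of weight larger than $k+\ell$. For degree two $L$-functions of level one, complete nonvanishing is the subject of the recent preprint \cite{Zag}.
\end{remark}

\subsection{An application to products of eigenforms}

Duke \cite{Duke} and Ghate \cite{Ghate} proved that a product of two level one eigenforms is an eigenform in only finitely many cases. By \eqref{eqn:Watson}, our theorems say that a typical product involves almost every eigenform of its weight. In the range considered in \cite{Huang2}, Markov's inequality gives the following statement, valid in each weight.

\begin{corollary}
Let $\ell\le k^{3/4}$ and $g\in H_\ell$. For all but $O(k^{31/32+\varepsilon})$ forms $f\in H_k$, at most $k^{31/32}$ of the coefficients in \eqref{eqn:product} vanish. For these $f$, the Hecke translates of $fg$ span a subspace of codimension at most $k^{31/32}$ in $S_{k+\ell}$.
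\end{corollary}

\subsection{Hecke operators in $2$-adic norms}

The proofs rest on three results about $T_2$ and $T_3$. Fix an embedding $\overline{\mathbb Q}\to\mathbb C_2$ and extend scalars to $\mathbb C_2$. From now on $v$ is the valuation with $v(2)=1$, and $|x|=2^{-v(x)}$ for $x\in\mathbb C_2$. We write $A\approx B$ if $k^{-C}\le A/B\le k^C$ for an absolute constant $C$, and $\LL$ for a fixed power of $\log k$, not always the same.

Let $\sa=\theta_3^4$, $\sbb=\theta_4^4$ and $\scc=\theta_2^4=\sa-\sbb$ be the usual forms of weight $2$ on $\Gamma(2)$. For $4\le\tau\le8$ define a norm on $M_k(\Gamma(2))$ by
\[
 \Big\|\sum_n x_n\,\sa^{k/2-n}\scc^n\Big\|_\tau=\max_n|x_n|\,2^{(\tau-8)n/2}.
\]
The same symbol denotes operator norms. Let $a_f$ be the eigenvalue of $T_2$ on $f$. We call $v(a_f)$ the slope of $f$. For $F$ of level one and weight $k$ put
\[
 F_0(z)=F\Big(\frac z2\Big),\quad F_1(z)=F\Big(\frac{z+1}2\Big),\quad F_\infty(z)=2^kF(2z),\quad \psi_F=F_0-F_1 .
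\]
On $M_k(\Gamma_0(2))$ let $U=U_2$ and $\cT=U+2^{k-1}U^{-1}$. The operator $\cT$ acts by $a_f$ on the span of $f$ and $f_\infty$, and by $\pm3\cdot2^{k/2-1}$ on newforms. Let $\Pi_\sigma$ be its spectral projector onto the eigenvalues of valuation at most $\sigma$.

\begin{theorem}\label{thm:slopes}
Let $0\le\sigma\le k/3$. The number of $f\in H_k$ with $v(a_f)\le\sigma$ is $\sigma/4+O(\LL)$. Moreover, each of
\[
 \|\Pi_\sigma\|_8,\qquad 2^{-\sigma}\|\cT^{-1}\Pi_\sigma\|_8,\qquad 2^{\sigma}\|\cT(1-\Pi_\sigma)\|_8
\]
is at most $2^{\sqrt k\LL}$.
\end{theorem}

The count is the distribution predicted by Gouv\^ea \cite{Gouvea}; see \cite{LTXZ} for larger primes under genericity conditions. We also need the operator bounds, so we give a direct proof. The idea of factoring the matrix of $U_2$ explicitly is due to Buzzard and Calegari \cite{BC}, and Loeffler \cite{Loeffler} used it to control spectral expansions in weight $0$.

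\begin{theorem}\label{thm:monomial}
Let $f\in H_k$ have slope $4p\le k/3$, and scale it so that $\|f\|_4=1$. For $4\le\tau\le8$ we have
\[
 \|a_ff\|_\tau\approx2^{-(8-\tau)p},\qquad \|f_\infty\|_\tau\approx2^{-(8-\tau)(k/4-p)},\qquad \|\psi_f\|_\tau\approx1 .
\]
\end{theorem}

Let $\cV_k=\{F\in M_k(\Gamma(2)):F(z+1)=-F(z)\}$. Set
\[
 T=4k+4-3T_3\quad(k\equiv2\bmod4),\qquad T=3^{2-k}T_3+4k-12\quad(k\equiv0\bmod4).
\]

\begin{theorem}\label{thm:T3}
\textup{(i)} There is a linear form $\Lambda$ on $\cV_k$ such that $|\Lambda(F)|\le\|F\|_8$ and
\[
 \max_{n\ge0}|\Lambda(T^nF)|\,2^{(\tau+1)n}\approx\|F\|_\tau\qquad(17/4\le\tau\le19/4).
\]
\textup{(ii)} For $0\le n\le k$ there is a monic polynomial $G_n$ of degree $n$ with
$\|G_n(T)\|_8\le2^{-9n+k^{3/4}\LL}$ on $M_k(\Gamma(2))$.
\end{theorem}

Part (i) is an explicit instance of the analyticity of Hecke operators on overconvergent forms found by Pan \cite{Pan}.

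Here is how these results are used. To a pair $(f,g)$ we attach four forms in $\cV_{k+\ell}$. They behave like monomials whose degrees add up to the dimension of the space, and $T$ lowers degrees by one. Four pairs with nearby slopes therefore produce a block Hankel determinant of almost full order which is not too small. On the other hand, each $h$ with $c(f,g,h)=0$ for all four pairs makes this determinant smaller. So few $h$ can have that property, and a counting argument finishes the proof.

\subsection{Plan for this paper}
In \S\ref{sec:prelim} we collect facts about forms of level two. In \S\ref{sec:nonvanishing} we deduce Theorems \ref{thm:main} and \ref{thm:everyg} from Theorems \ref{thm:slopes}--\ref{thm:T3}, which are proved in \S\ref{sec:Hecke}.

\medskip
\textbf{Notation.}
Implied constants are absolute, apart from their dependence on $\varepsilon$, and weights are assumed large when convenient. We write $(x)_n$ and $x^{\underline n}$ for rising and falling factorials, $VF(z)=F(2z)$, and $\CT$ for the constant term of a $q$-expansion. A family of vectors is orthogonal if the norm of every linear combination is the largest norm of its terms.

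\section{Preliminaries}\label{sec:prelim}

\subsection{Forms of level two}
Put $\lambda=\scc/\sa$, $X=(\sa+\sbb)/2$, $\Theta=\sa\sbb$ and
\[
 t=\frac{V\Delta}{\Delta}=\frac{\scc^2}{256\,\Theta}=\frac{\lambda^2}{256(1-\lambda)} .
\]
We use the classical identities $q\,dt/dq=Xt$, $\Delta=\Theta^3t$ and
\begin{align*}
 E_4&=\Theta(1+256t),& E_6&=X\Theta(1-512t),\\
 VE_4&=\Theta(1+16t),& VE_6&=X\Theta(1-8t).
\end{align*}
Write $k=4\kappa+2e$ with $e\in\{0,1\}$. The forms $b_n=X^e\Theta^\kappa t^n$, $0\le n\le\kappa$, are a basis of $M_k(\Gamma_0(2))$, and $\cV_k=\scc\,M_{k-2}(\Gamma_0(2))$. The forms $w_r=E_6^eE_4^{\kappa-e-3r}\Delta^r$, $0\le3r\le\kappa-e$, are a basis of $M_k(\Gamma)$, and
\begin{equation}\label{eqn:w}
\begin{split}
 w_r&=b_r(1-512t)^e(1+256t)^{\kappa-e-3r},\\
 Vw_r&=b_{2r}(1-8t)^e(1+16t)^{\kappa-e-3r}.
\end{split}
\end{equation}

For $F\in M_k(\Gamma_0(2))$ let $F'(z)=z^{-k}F(-1/z)$ and $F''(z)=F'(z+1)$. Define
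\[
 \Tr F=F+F'+F'',\qquad \pi F=F-\tfrac13\Tr F,\qquad \Psi F=F'-F''\in\cV_k .
\]
These maps commute with $T_3$, and $\Psi\pi=\Psi$. For a level one eigenform $f$ we have $f_\infty'=f_0$, $f_\infty''=f_1$ and
\begin{equation}\label{eqn:Hecke2}
 f_0+f_1+f_\infty=2a_ff,\qquad Uf=a_ff-\tfrac12f_\infty,\qquad Uf_\infty=2^kf .
\end{equation}
Let $\cE_k$ be the image of $\pi$. It has dimension $k/6+O(1)$, and a basis consisting of the newforms and the forms $\pi f_\infty$ with $f\in H_k\cup\{E_k\}$. By \eqref{eqn:Hecke2}, $(1-\pi)Uf=\frac23a_ff$. Since $U$ has trace $a_f$ on the span of $f,f_\infty$, and $U=\cT/3$ on newforms, we get
\begin{equation}\label{eqn:piUpi}
 \pi U\pi=\tfrac13\cT\pi,\qquad (1-\pi)U(1-\pi)=\tfrac23\cT(1-\pi).
\end{equation}
Finally, let $\mathcal A_k=\eta^{12}M_{k-6}(\Gamma)\subset\cV_k$ be the space of forms that transform by the sign character of $\Gamma/\Gamma(2)$. It has dimension $k/12+O(1)$.

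\subsection{Norms}
The number $\|F\|_\tau$ is the Gauss norm of the polynomial $F/\sa^{k/2}$ on the circle $|\lambda|=2^{(\tau-8)/2}$, on which $|t|=2^\tau$. It is multiplicative in $F$, log-convex in $\tau$, and invariant under $z\mapsto z+1$. Also
\begin{equation}\label{eqn:compare}
 \|F\|_\tau\le\|F\|_8\le2^{(8-\tau)k/4}\|F\|_\tau .
\end{equation}
As $\Gamma$ permutes $\pm\sa,\pm\sbb,\pm\scc$, it preserves $\|\cdot\|_8$.

Let $4<\tau<8$. The $b_n$ have distinct dominant exponents in $\lambda$, so they are orthogonal, and $\|b_n\|_\tau\asymp2^{\tau n}$. By \eqref{eqn:w}, the dominant terms of $w_r$ and $Vw_r$ are multiples of $b_r$ and $b_{\kappa-r}$. So all the $w_r$ and $Vw_r$ together are orthogonal, and
\begin{equation}\label{eqn:flip}
 \|F_\infty\|_\tau\asymp2^{(\tau-8)k/4}\|F\|_{12-\tau}\qquad(F\in M_k(\Gamma)).
\end{equation}
Orthogonality and \eqref{eqn:flip} extend to $\tau=4,8$ by continuity. For $f\in H_k$, the form $3f_\infty-2a_ff=(f_\infty-f_0)+(f_\infty-f_1)$ is a sum of two conjugates of $\psi_f$. Hence
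\begin{equation}\label{eqn:crude}
 \|a_ff\|_8\ll\|\psi_f\|_8\asymp\|f_\infty\|_8\asymp\|f\|_4 .
\end{equation}

\subsection{A Wronskian estimate}
The next lemma is in the spirit of the bounds of Dwork and Robba \cite{DR}.

\begin{lemma}\label{lem:Wr}
Let $|\cdot|$ be the Gauss norm on a circle whose radius is not in $|\mathbb C_2^\times|$. Let $u_1,u_2,u_3\in\mathbb C_2[\lambda]$ be nonzero, of degree at most $N$, and assume $|\sum x_iu_i|\ge\frac12\max|x_iu_i|$ for all constants $x_i$. Then their Wronskian with respect to $\delta=\lambda\,d/d\lambda$ satisfies
\[
 (2N)^{-3}|u_1u_2u_3|\le|\Wr(u_1,u_2,u_3)|\le|u_1u_2u_3| .
\]
\end{lemma}

\begin{proof}
The upper bound is clear. Let $\phi$ be a nonconstant rational function of degree at most $M$, and $x$ its constant Laurent coefficient on the circle. The dominant exponent of $\phi-x$ is a nonzero integer in $[-M,M]$. So $|\delta\phi|\ge|\phi-x|/M$.

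With $\phi_i=u_i/u_1$, this gives $|\delta(x_2\phi_2+x_3\phi_3)|\ge(2N)^{-1}\max|x_i\phi_i|$. Applying it again to $\chi=\delta\phi_3/\delta\phi_2$, of degree at most $2N$, gives $|\delta\chi|\ge(2N)^{-2}|\phi_3|/|\delta\phi_2|$. Now use $\Wr=u_1^3(\delta\phi_2)^2\delta\chi$.
\end{proof}

\section{The nonvanishing}\label{sec:nonvanishing}

In this section $m=k+\ell$, and we scale eigenforms so that $\|f\|_4=\|g\|_4=1$. To a pair $(f,g)$ we attach four elements of $\cV_m$ and four numbers:
\begin{gather*}
 N_1=a_ff\psi_g,\qquad N_2=f_\infty\psi_g,\qquad N_3=a_gg\psi_f,\qquad N_4=g_\infty\psi_f,\\
 p_1=\tfrac14v(a_f),\qquad p_2=\tfrac14k-p_1,\qquad p_3=\tfrac14v(a_g),\qquad p_4=\tfrac14\ell-p_3 .
\end{gather*}
We treat two cases at the same time. In both, $Y=\sqrt{mE}$.
\begin{itemize}
\item[(A)] Here $\ell\ge\sqrt m$, $\rho=4$ and $E=m^{3/4}\LL$. A \emph{box} is the set of pairs whose slopes lie in a rectangle inside $[0,k/3]\times[0,\ell/3]$ with sides at most $\sqrt m$. Let $(x,y)$ be the centre of the rectangle.
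\item[(B)] Here $g\in H_\ell$ is fixed and arbitrary, $\rho=2$ and $E=m^{3/4}\LL+\ell$. A \emph{box} is the set of pairs $(f,g)$ with $v(a_f)$ in an interval inside $[0,k/3-Y]$ of length at most $\sqrt m$. Let $x$ be its centre.
\end{itemize}
We may assume that $E/m$ is less than a small constant, as otherwise there is nothing to prove. Pairs $(f^{(s)},g^{(s)})$, $1\le s\le\rho$, in one box are called \emph{separated} if
\[
 p_r^{(s)}\ge p_r^{(r)}+(\log m)^2\qquad(1\le r,s\le\rho,\ r\ne s).
\]

Let $\cE'=(1-\Pi_{m/3})\cE_m$ and let $\mathcal O\subset\cE'$ be its subspace of oldforms. Then $\dim\mathcal O\ll\LL$ by Theorem \ref{thm:slopes}. The surjection $\cE'\to\cE'/\mathcal O$ induced by $\cT$ is diagonal in suitable orthonormal bases for $\|\cdot\|_8$ and its quotient norm. Let $\varsigma_j$ be the valuations of the diagonal entries; they depend only on $m$. For a box $\mathcal B$ in case (A) put
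\[
 \sigma_1=x+y,\qquad\sigma_2=\min(\ell+x-y,\ k+y-x),
\]
and let $n(\mathcal B)$ be the number of $j$ with $\sigma_2-Y\le\varsigma_j\le\sigma_2+Y$. In case (B) put $n(\mathcal B)=0$.

\begin{proposition}\label{prop:key}
For separated pairs in a box $\mathcal B$, let $Z$ be the number of $h\in H_m$ with $c(f^{(s)},g^{(s)},h)=0$ for all $s\le\rho$. Then $Z\ll Y+n(\mathcal B)$.
\end{proposition}

The proof occupies the next three subsections.

\subsection{A Hankel determinant}
Put $\nu_r^{(s)}(n)=2^{-9n}\Lambda(T^nN_r^{(s)})$. For $r\le\rho$ and $13/4\le\beta\le15/4$, Theorems \ref{thm:monomial} and \ref{thm:T3}(i) give
\begin{equation}\label{eqn:nu}
 \max_n|\nu_r^{(s)}(n)|\,2^{-\beta n}\approx\|N_r^{(s)}\|_{8-\beta}=2^{-\beta p_r^{(s)}+O(E)} .
\end{equation}
In case (B) we have used $\|\psi_g\|_\tau=2^{O(\ell)}$, which follows from \eqref{eqn:compare} and \eqref{eqn:crude}.

Fix an irrational $\beta\in(3.4,3.6)$. For $s=r$, the maximum in \eqref{eqn:nu} is attained at a single index $n=q_r$. Comparing with $\beta=13/4$ and $\beta=15/4$, we find
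\[
 q_r=p_r^{(r)}+O(E),\qquad|\nu_r^{(r)}(q_r)|=2^{O(E)} .
\]
For $s\ne r$ the maximum is strictly smaller than for $s=r$. Indeed, the ratio of the two maxima is $\approx2^{-\beta(p_r^{(s)}-p_r^{(r)})}$; in case (B) the factor $\|\psi_g\|_{8-\beta}$ cancels.

Let $\mathsf H$ be the matrix with rows $(r,n)$, $0\le n\le q_r$, columns $(s,u)$, $0\le u\le q_s$, and entries $\nu_r^{(s)}(n+u)$. Its order is
\begin{equation}\label{eqn:order}
 D=\sum_{r\le\rho}(q_r+1)=m/4+O(E).
\end{equation}
The sum of the numbers $n+u$ is the same in every term of the determinant. So the term with $s=r$ and $u=q_r-n$ in each row is strictly larger than every other, and
\begin{equation}\label{eqn:lower}
 |\det\mathsf H|=\prod_{r\le\rho}|\nu_r^{(r)}(q_r)|^{q_r+1}\ge2^{-O(mE)} .
\end{equation}

Put $\widetilde G_n=2^{-9n}G_n(T)$, so that $\|\widetilde G_n\|_8\le2^{O(E)}$ by Theorem \ref{thm:T3}(ii). Since the $G_n$ are monic, we may replace the entries of $\mathsf H$ by
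$\Lambda(\widetilde G_n\widetilde G_uN_r^{(s)})$ without changing the determinant. We do so.

\subsection{Relations at the prime two}
For a pair $(f,g)$ define $P,Q,R\in\cE_m$ and $S\in\mathcal A_m$ by
\begin{gather*}
 P=\pi(fg_\infty),\qquad Q=\pi(f_\infty g),\qquad R=\pi(f_\infty g_\infty),\\
 S=f_0g_1-f_1g_0+f_1g_\infty-f_\infty g_1+f_\infty g_0-f_0g_\infty .
\end{gather*}
From \eqref{eqn:Hecke2} we obtain
\begin{gather*}
 \Psi(a_fP)=N_1,\qquad\Psi(a_gQ)=N_3,\\
 \Psi R=N_1+N_3-\tfrac12(N_2+N_4),\qquad S=N_3-N_1+\tfrac32(N_2-N_4).
\end{gather*}
This system can be solved for the $N_r$. Let
\[
 \mathbf v=(a_fP,a_gQ,R,S)\ \text{ in case (A)},\qquad \mathbf v=(a_fP,Q,R,S)\ \text{ in case (B)}.
\]
We give $\cE_m^3\oplus\mathcal A_m$ the norm $\|\cdot\|_8$. The column $(s,u)$ of $\mathsf H$ is the image of $\widetilde G_u\mathbf v^{(s)}$ under a linear map of norm $\le2^{O(E)}$ which does not depend on $(s,u)$. By \eqref{eqn:compare} and \eqref{eqn:crude}, these vectors also have norm $\le2^{O(E)}$.

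We have $U(fg_\infty)=2^\ell g\,Uf$ and $\Tr(fg_\infty)=2a_gfg$. Also $\pi U(fg)=-R/2$, because $T_2(fg)$ has level one. So \eqref{eqn:Hecke2} and \eqref{eqn:piUpi} give
\begin{equation}\label{eqn:rel}
 \cT P=a_gR-3\cdot2^{\ell-1}Q,\qquad \cT Q=a_fR-3\cdot2^{k-1}P .
\end{equation}
Moreover $R=\sum_hc(f,g,h)\,\pi h_\infty$. If $c(f,g,h)=0$ and $v(a_h)\le m/3$, then $a_h^2\ne9\cdot2^{m-2}$, and \eqref{eqn:rel} shows that $P$ and $Q$ have no $\pi h_\infty$-component either. All of these properties persist after applying $\widetilde G_u$ or a spectral projector of $\cT$.

\subsection{An upper bound for the determinant}
Call a vector \emph{negligible} if its norm is at most $2^{O(E)-Y}$.

\begin{lemma}\label{lem:rank}
Up to negligible errors, all the vectors $\widetilde G_u\mathbf v^{(s)}$ lie in one subspace of dimension at most $m/4-Z+n(\mathcal B)+O(Y)$.
\end{lemma}

\begin{proof}
The last coordinate contributes $\dim\mathcal A_m$. We split the first three according to the valuations of the eigenvalues of $\cT$, and denote a piece by $(A,B,C)$. By Theorem \ref{thm:slopes}, each piece below has norm at most $2^{O(E)}$.

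Consider case (A). Put $\alpha=a_fa_g$, $\gamma=3\cdot2^{\ell-1}a_f/a_g$ and $\gamma'=3\cdot2^{k-1}a_g/a_f$. Then \eqref{eqn:rel} becomes
\begin{equation}\label{eqn:rel2}
 \cT A=\alpha C-\gamma B,\qquad\cT B=\alpha C-\gamma'A,\qquad \cT(A-B)=\gamma'A-\gamma B .
\end{equation}
These relations are symmetric under $(A,\gamma)\leftrightarrow(B,\gamma')$, so we may suppose $\sigma_2=\ell+x-y$. For each pair in the box, the valuations of $\alpha,\gamma,\gamma'$ are $\sigma_1,\sigma_2,m-\sigma_2$, up to $O(\sqrt m)$. Note that $\sigma_1\le\sigma_2\le m/2$ and $\sigma_1\le m/3$. We apply Theorem \ref{thm:slopes} on three subranges of $[0,m/3]$, some of which may be empty.
\begin{itemize}
\item For valuations at most $\sigma_1-Y$, the first two relations show that $A$ and $B$ are negligible.
\item For valuations in $(\sigma_1+Y,\sigma_2-Y]$, the second relation shows that $C$ is negligible, and the third that $A-B$ is negligible.
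\item For valuations in $(\sigma_2+Y,m/3]$, the second relation shows that $C$ is negligible, and the third that $B$ is negligible.
\end{itemize}
So in these ranges the piece is close to a vector of the shape $(0,0,C)$, $(A,A,0)$ or $(A,0,0)$, respectively. The shape does not depend on $s$. Each eigenform with slope in one of the ranges thus contributes one dimension, unless it is counted by $Z$, in which case it contributes none. The rest of $[0,m/3]$ contains $O(Y)$ slopes and contributes $O(Y)$.

It remains to treat the piece in $\cE'$. Here $C\in\mathcal O$, so $\cT A\equiv-\gamma B\pmod{\mathcal O}$. In the bases defining the $\varsigma_j$, the $j$-th coordinate of $A$ is negligible if $\varsigma_j<\sigma_2-Y$, and that of $B\bmod\mathcal O$ is negligible if $\varsigma_j>\sigma_2+Y$. This piece contributes at most $\dim\cE'+n(\mathcal B)+O(\LL)$. Since $\dim\cE_m+\dim\mathcal A_m=m/4+O(1)$, case (A) follows.

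In case (B) the relations read
\[
 a_f^{-1}\cT A=a_gC-3\cdot2^{\ell-1}B,\qquad a_f^{-1}\cT B=C-3\cdot2^{k-1}a_f^{-2}A .
\]
Here $|a_g|\le1$, $\ell\le E$ and $v(2^ka_f^{-2})\ge Y$. For valuations at most $x-Y$, both $A$ and $B$ are negligible. For all valuations above $x+Y$, the second relation shows that $C$ is negligible, and then the first shows that $B$ is. We count dimensions as before.
\end{proof}

Let $w$ be the dimension in Lemma \ref{lem:rank}. Write each column of $\mathsf H$ as a vector in a fixed space of dimension at most $w$ plus a negligible vector. If $w<D$, multilinearity gives
\[
 |\det\mathsf H|\le2^{O(mE)-(D-w)Y}.
\]
By \eqref{eqn:lower}, $D-w\le O(mE/Y)=O(Y)$. Together with \eqref{eqn:order}, this proves Proposition \ref{prop:key}.

\subsection{Counting the zeros}
For a box $\mathcal B$ and $h\in H_m$, let $\delta_h(\mathcal B)$ be the proportion of pairs in $\mathcal B$ with $c(f,g,h)=0$.

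\begin{proof}[Proof of Theorem \ref{thm:everyg}]
We use case (B). Discard the $O(Y)$ forms $f$ of slope above $k/3-Y$, and split the others into boxes of length $\asymp\sqrt m$. By Theorem \ref{thm:slopes}, a box has $N\asymp\sqrt m$ elements, and each $f$ has at most $O(\LL)$ forms within distance $4(\log m)^2$ in slope. So at least $\frac12\delta_h^2N^2-O(N\LL)$ separated couples vanish at $h$. Summing over $h$ and using Proposition \ref{prop:key}, we get
\[
 \sum_h\delta_h(\mathcal B)^2\ll Y+\sqrt m\LL\ll Y .
\]
By the Cauchy--Schwarz inequality, the mean of $\delta_h(\mathcal B)$ is $O((E/m)^{1/4})$. The theorem follows from \eqref{eqn:Watson}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\ell<\sqrt m$, sum Theorem \ref{thm:everyg} over $g$. Otherwise we use case (A). Tile $[0,k/3]\times[0,\ell/3]$ by equal rectangles with sides $\asymp\sqrt m$. This misses a proportion $O(\LL/\sqrt m)$ of the pairs.

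Fix a box with $N$ elements and an $h$ with $\delta=\delta_h(\mathcal B)\ge m^{-1/96}$. Cut the rectangle into $M^2$ equal cells, where $M=\lceil25/\delta\rceil$. By Theorem \ref{thm:slopes}, each cell holds $(1+o(1))N/M^2$ pairs. Call a cell heavy if at least $\delta N/(2M^2)$ of its pairs vanish at $h$. There are at least $\delta M^2/3>8M$ heavy cells. So some heavy cell is not among the first two or last two heavy cells of its row or of its column. There are then heavy cells at least two steps to its left, to its right, below it and above it. Any four pairs taken from these cells, in this order, are separated. Hence $\gg\delta^{12}N^4$ separated quadruples vanish at $h$.

Summing over $h$, and treating the smaller $\delta_h$ trivially, we obtain from Proposition \ref{prop:key}
\[
 \sum_h\delta_h(\mathcal B)^{12}\ll Y+n(\mathcal B).
\]
A given $\varsigma_j$ is within $Y$ of $\sigma_2$ for a proportion $O(Y/k)$ of the boxes, as we see by fixing $y$ and varying $x$. So $n(\mathcal B)$ has mean $O(Y)$. By H\"older's inequality, the mean of $\delta_h(\mathcal B)$ over $h$ and $\mathcal B$ is $O((Y/m)^{1/12})=O(m^{-1/96}\LL)$. This proves the theorem.
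\end{proof}

\section{Hecke operators in $2$-adic norms}\label{sec:Hecke}

We now prove Theorems \ref{thm:slopes}, \ref{thm:monomial} and \ref{thm:T3}.

\subsection{The slopes}
Let $(u_{r,n})$ be the matrix of $U$ in the basis $b_n$, and put $\tilde u_{r,n}=2^{4n-8r}u_{r,n}$. Let $s_0=\lceil\kappa/3\rceil$. We write $U_{<s}$ for the block with $0\le r,n<s$, and $\Delta_s=\det U_{<s}$.

\subsubsection{The matrix of $U$}
Expand $Ub_n=\sum_{r\ge0}\mathsf k_{r,n}w_r$ as a $q$-series. Since $E_6/E_4$ is the logarithmic derivative of $\Delta/E_4^3$, we have
\[
 \mathsf k_{r,n}=\CT\Big(Ub_n\cdot\frac{E_6}{E_4w_r}\Big)=\CT\Big(b_n\cdot V\frac{E_6}{E_4w_r}\Big).
\]
By \eqref{eqn:w} and $q\,dt/dq=Xt$, this is the coefficient of $t^{2r-n}$ in $(1-8t)^{1-e}(1+16t)^{3r-\kappa+e-1}$. In particular $|\tilde u_{r,n}|\le2$ for all $r,n$. For $r,n<s_0$ we get
\begin{equation}\label{eqn:kernel}
 \mathsf k_{r,n}=\frac{256^r}{(-16)^n}\binom{\kappa-r-1}{2r}\Big(\frac{2\kappa-3n}{2\kappa-6r}\Big)^{1-e}K_n(r),
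\end{equation}
where we use the rational functions
\[
 K_n(r)=\frac{(2r)^{\underline n}}{(\kappa-r-1)^{\underline n}},\qquad J_n(r)=\frac{r^{\underline n}}{(\kappa-r-1)^{\underline n}} .
\]
The families $(K_n)_{n\le i}$ and $(J_n)_{n\le i}$ span the same space. We pass between them by an inversion of Gould--Hsu type \cite{GH}. Let $(\phi_n,\xi_n)$ be $(K_n,n/2)$ or $(J_n,n)$. The coefficient of $\phi_n$ in a function $F$ of this space is the sum of the residues of
\[
 \frac{(\kappa-n-\xi_n)F(r)}{\phi_n(r)(r-\xi_n)(\kappa-n-r)}
\]
at $\xi_0,\dots,\xi_n$. To check this, take $F=\phi_i$. For $i>n$ these points are not poles, and for $i=n$ the sum is $1$. For $i<n$ there are no other poles and the function is $O(r^{-2})$ at infinity.

It follows that the inverse of the lower triangular matrix $(J_i(r))_{r,i}$ has entries
\begin{equation}\label{eqn:Jinv}
 \frac{(-1)^{i-r}(\kappa-2i)(\kappa-r-1)^{\underline i}}{(\kappa-r-i)\,r!\,(i-r)!}\qquad(r\le i).
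\end{equation}
Also $J_i=\sum_{n\le i}C_{n,i}K_n$, where, summing instead over the poles $r=\kappa-j$,
\begin{equation}\label{eqn:C}
 C_{n,i}=(2\kappa-3n)\sum_{j=n}^i\frac{(-1)^{i-j}(\kappa-j)^{\underline i}}{(j-n)!\,(i-j)!\,(2\kappa-2j)^{\underline{n+1}}} .
\end{equation}
Since $v(n!)=n+O(\log k)$ for $n\le2\kappa$, each term in \eqref{eqn:Jinv} and \eqref{eqn:C} has valuation $O(\log k)$. So do the two middle factors in \eqref{eqn:kernel}. The change of basis between $256^rw_r$ and $256^rb_r$ is integral and unipotent. Therefore
\begin{equation}\label{eqn:inverse}
 \text{all entries of }(\widetilde U_{<s})^{-1}\text{ have absolute value at most }k^{O(1)}\quad(s\le s_0).
\end{equation}
In particular $|\Delta_{s+1}/\Delta_s|\approx2^{-4s}$ for $s<s_0$.

Put $\omega_s=|\Delta_s|$ for $s\le s_0$, and $\omega_{s+1}=k^{C}2^{-4s}\omega_s$ for $s\ge s_0$, with $C$ a large constant. For a set $I$ of $s$ indices let $\mu(I)=\sum_{i\in I}i-\binom s2$. We claim that the minor of $U$ with rows $I$ and columns $I'$, normalized for $\|\cdot\|_\tau$, is at most
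\begin{equation}\label{eqn:minor}
 \omega_s\,k^{O(\sqrt{\mu(I)}+\sqrt{\mu(I')})}\,2^{-(8-\tau)\mu(I)-(\tau-4)\mu(I')} .
\end{equation}
Write $\widetilde U=\left(\begin{smallmatrix}M_1&M_2\\M_3&M_4\end{smallmatrix}\right)$ with $M_1$ of order $s'=\min(s,s_0)$. The corresponding minor of $\widetilde U$ is $\pm\det M_1$ times a minor of
\[
 \begin{pmatrix}M_1^{-1}&-M_1^{-1}M_2\\M_3M_1^{-1}&M_4-M_3M_1^{-1}M_2\end{pmatrix},
\]
whose entries are at most $k^{O(1)}$. The order of that minor is $\#(I\setminus[0,s'))+\#([0,s')\setminus I')$. A set $I$ omitting $j$ integers of $[0,s)$ has $\mu(I)\ge j^2$. So the order is at most $s-s'+\sqrt{\mu(I)}+\sqrt{\mu(I')}$, which gives \eqref{eqn:minor}. With $\tau_*=8-k^{-1/2}$, we deduce
\begin{equation}\label{eqn:wedge}
 |\tr\wedge^sU|\le2^{\LL}\omega_s,\qquad\|\wedge^sU\|_{\tau_*}\le2^{\sqrt k\LL}\omega_s .
\end{equation}

\subsubsection{A lower bound for the characteristic polynomial}

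\begin{lemma}\label{lem:cut}
Every subinterval of $[0,s_0]$ of length $\LL$ contains an integer $s$ with $|\tr\wedge^sU|\ge\omega_s/2$.
\end{lemma}

\begin{proof}
Let $N=\lceil(\log k)^3\rceil$ and $N\le s\le s_0-N$. In the sum of principal minors defining $\tr\wedge^sU$, keep the sets with $[0,s-N)\subset I\subset[0,s+N)$, and call their total $\Delta_s\Phi(s)$. The other sets have $\mu(I)\ge N$, so they contribute less than $\omega_s/2$ by \eqref{eqn:minor}. It suffices to find $s$ with $v(\Phi(s))<1$.

Use the basis $64^nb_n$. By \eqref{eqn:w}, \eqref{eqn:kernel} and \eqref{eqn:C}, we have $U_{<s_0}=\mathsf{GADB}$, where $\mathsf G,\mathsf A$ are lower unipotent, $\mathsf D$ is diagonal and $\mathsf B$ is upper unipotent. The entry $\mathsf G_{i+d,i}$ is the coefficient of $z^d$ in $(1-8z)^e(1+4z)^{\kappa-e-3i}$. With $y_i=\kappa-2i-1$ and $d\ge1$,
\begin{align*}
 \mathsf A_{i+d,i}&=\frac{(\kappa-e-3i)^{\underline{3d}}}{d!\,(i+\frac12)_d\,y_i^{\underline d}},\qquad
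 \frac{\mathsf D_{i+1}}{\mathsf D_i}=-\frac{4(\kappa-e-3i)^{\underline3}\,(2\kappa-1+e-3i)^{\underline3}}{(2i+1)(2\kappa-2i-1)\,y_i^2(y_i^2-1)},\\
 (\mathsf B^{-1})_{i-d,i}&=(-4)^d(2\kappa-3i+3ed)\sum_{j=0}^d\frac{(-1)^j(2\kappa-3i+1)_{2j+d-1}}{4^jj!\,(d-j)!\,(\kappa-i+\frac12)_j\,(\kappa-2i+1)_j}.
\end{align*}
Restrict all four matrices to the indices in $[s-N,s+N)$. Their product is then the Schur complement of $U_{<s-N}$ in $U_{<s+N}$. Hence
\begin{equation}\label{eqn:Phi}
 \Phi(s)=\frac{\tr\wedge^N(\mathsf{DBGA})}{\mathsf D_{s-N}\cdots\mathsf D_{s-1}} .
\end{equation}
This is a rational function of $s$ of degree $N^{O(1)}$, with poles only in $\frac12\mathbb Z$.

Choose $s_1\in\{0,1\}$ with $4\nmid\kappa-2s_1+1$. Regard $s$ as a variable, and extend $v$ by the Gauss norm on the disc $|s-s_1|\le1/2$. A product of $n$ consecutive factors $c-3s$, with $c\in\mathbb Z$, has valuation at least $\lfloor n/2\rfloor$. A product of $n$ consecutive factors $c-2s$ has valuation at most $\lceil n/2\rceil+\lceil n/4\rceil$. The formulas above now give the following.
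\begin{itemize}
\item The off-diagonal entries of $\mathsf G$ have positive valuation.
\item The entries of $\mathsf A$ and $\mathsf B^{-1}$ at distance $d\ge2$ from the diagonal have valuation at least $d-\lceil d/4\rceil>0$. Those joining $i$ and $i+1$ have valuation at least $2-v(y_i)$.
\item We have $v(\mathsf D_{i+1}/\mathsf D_i)\ge4-v(y_i^2(y_i^2-1))$.
\end{itemize}
The last two bounds are nonnegative, and they are positive unless $v(y_i)=2$. By the choice of $s_1$ they are positive for $i=s-1$. Thus $\mathsf{BGA}$ is integral, and its reduction is block diagonal for the cut between $s-1$ and $s$, with blocks of determinant $1$. The valuations $v(\mathsf D_i)$ are nondecreasing and jump at the cut. So \eqref{eqn:Phi} gives $v(\Phi-1)>0$ for the Gauss norm.

Consequently $\Phi$ has the same number $n\le N^{O(1)}$ of zeros $\zeta$ and of poles $\varpi$ in the disc, and for integers $s\equiv s_1\pmod 2$,
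\[
 v(\Phi(s))=\sum_\zeta v(s-\zeta)-\sum_\varpi v(s-\varpi).
\]
Let $\Sigma(s)$ be the right side with $v$ replaced by $\min(v,j)$. Let $s$ run over the $2^{j-1}$ integers of this parity in an interval of length $2^j$. For $0<u\le j$, the set of $s$ with $v(s-\zeta)\ge u$ is empty or is a class modulo $2^{\lceil u\rceil}$. For a pole, which is an integer, it is never empty. Hence $\sum_s\Sigma(s)\le0$. Also $\Sigma(s)\ge-nj$ always, and $v(\Phi(s))\le\Sigma(s)$ with at most $n$ exceptions. So some $s$ has $v(\Phi(s))\le n^2j/(2^{j-1}-n)$. This is less than $1$ when $2^j$ is a large enough power of $\log k$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:slopes}}
Let $0\le\sigma\le k/3+1$. Since $\omega_{s+1}/\omega_s\approx2^{-4s}$, the sequence $\omega_s2^{\sigma s}$ attains its maximum $\Omega$ at $s=\sigma/4+O(\log k)$, and its logarithm decreases quadratically away from there. Lemma \ref{lem:cut} gives
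\begin{equation}\label{eqn:det}
 \max_s|\tr\wedge^sU|\,2^{\sigma s}\ge2^{-\LL}\Omega .
\end{equation}
By \eqref{eqn:wedge}, every maximizing $s$ is $\sigma/4+O(\LL)$. By the theory of Newton polygons, $U$ has $\sigma/4+O(\LL)$ eigenvalues of valuation at most $\sigma$. Each level one eigenform $f$ of slope at most $\sigma$ supplies one such eigenvalue, the root $\alpha$ of $z^2-a_fz+2^{k-1}$ with $v(\alpha)=v(a_f)$, and there are no others. This proves the count.

Let $P_\sigma$ be the spectral projector of $U$ onto these eigenvalues. Suppose first that $\sigma$ is irrational. On the circle $|z|=2^\sigma$, the left side of \eqref{eqn:det} is the Gauss norm of $\det(1-zU)$. By \eqref{eqn:wedge}, the adjugate of $1-zU$ has $\tau_*$-norm at most $2^{\sqrt k\LL}\Omega$ there. On this circle
\[
 (1-zU)^{-1}=\sum_{r\ge0}z^rU^r(1-P_\sigma)-\sum_{r\ge1}z^{-r}U^{-r}P_\sigma .
\]
Bounding the coefficients and using \eqref{eqn:compare}, we get
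\begin{equation}\label{eqn:Uproj}
 \|U^r(1-P_\sigma)\|_8\le2^{\sqrt k\LL-r\sigma},\qquad\|U^{-r}P_\sigma\|_8\le2^{\sqrt k\LL+r\sigma}\qquad(r\ge0).
\end{equation}
Taking limits from the right extends this to all $\sigma\le k/3$.

It remains to pass from $U$ to $\cT$. On the range of $P_\sigma$ put $\epsilon=2^{k-1}U^{-2}$. For $f$ of slope at most $\sigma$, \eqref{eqn:Hecke2} gives $P_\sigma f=(1-\epsilon)^{-1}(f-f_\infty/(2\alpha))$, with $\epsilon$ acting by its eigenvalue. Thus $P_\sigma$ has diagonal entries
\[
 w(\epsilon)=\frac{2-\epsilon}{3(1-\epsilon)}\quad\text{and}\quad w(\epsilon)=\frac{1-2\epsilon}{3(1-\epsilon)}
\]
in the basis $f,\pi f_\infty$. Let $\pi'$ be $1-\pi$ or $\pi$, respectively. Using \eqref{eqn:piUpi}, we find for $r=0,1$ that
\begin{align*}
 \cT^{-r}\Pi_\sigma\pi'&=\pi'\,\frac{U^{-r}P_\sigma}{(1+\epsilon)^rw(\epsilon)}\,\pi',\\
 \cT(1-\Pi_\sigma)\pi'&=\pi'\Big(\frac{U(1-P_\sigma)}{w(0)}+\Big(\frac1{w(0)}-\frac{1+\epsilon}{w(\epsilon)}\Big)UP_\sigma\Big)\pi' .
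\end{align*}
Expand in powers of $\epsilon$. The $n$-th coefficients have absolute value at most $2^{n+1}$, while each power of $\epsilon$ gains $2^{-(k/3-1)}$ in \eqref{eqn:Uproj}. The series multiplying $UP_\sigma$ has no constant term. The three bounds follow. \qed

\subsection{A single eigenform}
We prove Theorem \ref{thm:monomial}. By \eqref{eqn:crude}, $\|f\|_8\ll2^{4p}$. Let $F=f-f_\infty/(2\alpha)$, so that $UF=\alpha F$ and $v(\alpha)=4p$. Since $4p\le k/3$, \eqref{eqn:flip} shows that $\|F\|_\tau=\|f\|_\tau$ for $\tau=4$ and $\tau=6$.

Split $F=F^{<s}+F^{\ge s}$ in the basis $b_n$, where $s\le s_0$. The bound $|\tilde u_{r,n}|\le2$ and \eqref{eqn:inverse} give
\[
 \|F^{<s}\|_4\le k^{O(1)}\max\big(2^{4s-4p}\|F^{<s}\|_4,\ \|F^{\ge s}\|_4\big).
\]
Take $s=\max(0,\lfloor p-C\log k\rfloor)$ with $C$ large. Then $\|F\|_4\le k^{O(1)}\|F^{\ge s}\|_4$, and so $\|f\|_6\ge k^{-O(1)}2^{2p}$. The convex function $\log_2\|f\|_\tau$ is therefore $p(\tau-4)+O(\log k)$ on $[4,8]$. With \eqref{eqn:flip}, this gives the first two estimates.

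Since $a_f\ne0$, the forms $\psi_f,f,f_\infty$ span the same space as $f_0,f_1,f_\infty$. So their Wronskian $W$ with respect to $q\,d/dq$ satisfies $W^2\in M_{6k+12}(\Gamma)$. Expanding $W^2$ in the orthogonal basis $w_r$ gives $\|W\|_8\ll2^k\|W\|_4$.

The forms $f,f_\infty$ are orthogonal and fixed by the isometry $z\mapsto z+1$, while $\psi_f$ changes sign. So Lemma \ref{lem:Wr} applies to the three forms divided by $\sa^{k/2}$. As $q\,d/dq=\frac12\sbb\,\lambda\,d/d\lambda$, we get
\[
 \|W\|_\tau\approx\|\psi_f\|_\tau\|f\|_\tau\|f_\infty\|_\tau\approx2^{(\tau-8)k/4+4p}\|\psi_f\|_\tau ,
\]
first for irrational $\tau$ and then for all $\tau$ by continuity. Hence $\|\psi_f\|_8\le k^{O(1)}\|\psi_f\|_4$. The third estimate now follows from \eqref{eqn:compare} and \eqref{eqn:crude}. \qed

\subsection{The operator $T_3$}
We prove Theorem \ref{thm:T3}. We start from the cubic transformation of theta functions. With $u=\theta_2(3z)^2/\theta_2(z)^2$, one has
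\begin{equation}\label{eqn:cubic}
\begin{gathered}
 \lambda=\frac{16u}{(1-u)(1+3u)^3},\qquad\frac{\scc(3z)}{\scc(z)}=u^2,\\
 \frac{\sa(3z)}{\sa(z)}=\Big(\frac{1-u}{1+3u}\Big)^2,\qquad\frac{\sbb(3z)}{\sbb(z)}=\Big(\frac{1+u}{1-3u}\Big)^2 .
\end{gathered}
\end{equation}
See \cite[Chapter 19, Entry 5]{Berndt}, where the parameter is $2u/(1-u)$. The form $T_3F$ is $3^{k-1}$ times the sum of $F(3z)$ over the four roots $u$ of the first equation. This also holds for forms with poles at the cusps, of any even weight.

\subsubsection{Proof of \textup{(i)}}
Write $k-2=4\kappa'+2e'$ with $e'\in\{0,1\}$, and put $\mathsf e_n=\scc X^{e'}\Theta^{\kappa'}t^n$ for $n\in\mathbb Z$. For $F=\sum F(n)\mathsf e_n$ let $\Lambda(F)=F(0)$. Put $\upsilon=\tau+1\in[21/4,23/4]$. Consider operators
\[
 \mathsf e_n\mapsto\sum_{d\in\mathbb Z}\gamma_d(n)\,\mathsf e_{n+d},
\]
where each $\gamma_d$ is a power series convergent on the closed unit disc, with Gauss norm $\|\gamma_d\|$, and $\|\gamma_d\|2^{d\upsilon}\to0$. They form a Banach algebra with norm $\max_d\|\gamma_d\|2^{d\upsilon}$. Let $\partial\mathsf e_n=n\mathsf e_{n-1}$. We claim that in this algebra
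\begin{equation}\label{eqn:shift}
 \|T-\partial\|\le2^{-1/8}\|\partial\|=2^{-\upsilon-1/8}.
\end{equation}

First let $e'=0$, and allow any $\kappa'\in\mathbb Z$. With $x=1/t$ and $y=1-9u^2$, \eqref{eqn:cubic} gives $y^4+8y^3+xy-x=0$ and
\begin{align*}
 \frac{3T_3\mathsf e_n}{\mathsf e_n}&=\sum_y(1-y)^{2n+1}(1+8/y)^{2\kappa'-2n}\\
 &=\sum_{i,j\ge0}(-1)^i8^j\binom{2n+1}i\binom{2\kappa'-2n}j\,\mathsf p_{i-j},
\end{align*}
where $\mathsf p_r=\sum_yy^r$. Newton's identities give $\mathsf p_0=4$ and
\begin{align*}
 (\mathsf p_1,\mathsf p_2,\mathsf p_3,\mathsf p_4)&=(-8,\ 64,\ -512-3x,\ 4096+36x),\\
 (\mathsf p_{-1},\mathsf p_{-2},\mathsf p_{-3},\mathsf p_{-4})&=(1,\ 1,\ 1+24t,\ 1+36t).
\end{align*}
On the circle $v(x)=\upsilon$, every root has $v(y)=\upsilon/4$. The polynomial $\binom{c\pm2n}i$, with $c\in\mathbb Z$, has Gauss valuation at least $-v(\lfloor i/2\rfloor!)$. So the term $(i,j)$ has valuation at least
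\[
 (i+j)\upsilon/4+j/8-v(\lfloor i/2\rfloor!)-v(\lfloor j/2\rfloor!).
\]
This is at least $\upsilon+1/8$ when $i+j\ge4$, except for $(4,0)$ and $(0,4)$. For those two terms the values of $\mathsf p_{\pm4}$ give the same bound. The terms with $i+j\le1$ add up to $4k+4$. The term $(3,0)$ is $n(4n^2-1)(x+512/3)$. The remaining terms have valuation at least $6$. This proves \eqref{eqn:shift} for $e'=0$.

If $e'=1$, let $\tilde{\mathsf e}_j=\scc\,\Theta^{-\kappa'-1}t^j$ be the basis in weight $2-k$, which the first case covers. Under the pairing $\CT(FG)$, the basis dual to $\mathsf e_n$ is $\tilde{\mathsf e}_{-n-1}/256$. From $q$-expansions, $\CT(T_3F\cdot G)=3^{k-1}\CT(F\cdot T_3G)$. So $T$ in weight $k$ is minus the transpose of $T$ in weight $2-k$. Transposition replaces $\gamma_d(n)$ by $\gamma_d(-n-d-1)$. It preserves the norm and sends $\partial$ to $-\partial$. This proves \eqref{eqn:shift}.

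It follows that $\|T^r-\partial^r\|\le2^{-r\upsilon-1/8}$. Since $T^r$ preserves holomorphy at $\infty$, its coefficient $\gamma_{-s}(n)$ vanishes at $n=0,\dots,s-1$, and so is divisible by $n^{\underline s}$. Therefore
\begin{equation}\label{eqn:moments}
 \Lambda(T^rF)=\sum_{s\ge0}\alpha_{r,s}\,s!\,F(s),\qquad|\alpha_{r,s}-\delta_{r,s}|\le2^{\upsilon(s-r)-1/8}.
\end{equation}
Thus $\max_r|\Lambda(T^rF)|2^{\upsilon r}=\max_s|s!F(s)|2^{\upsilon s}$. Since $|s!|\approx2^{-s}$ for $s\le k$, part (i) follows.

\subsubsection{Proof of \textup{(ii)} on level one}
Let $d=\lfloor k^{3/8}\rfloor$. By a Neumann series, $(\alpha_{r,s})$ has an inverse $(\beta_{r,s})$ satisfying the bounds in \eqref{eqn:moments} for every $\upsilon\in[21/4,23/4]$. So $\sum_s\beta_{d,s}z^s$ converges for $|z|\le2^{-11/2}$, with dominant term $z^d$. By Weierstrass preparation, it is a unit of norm one times a monic polynomial $G$ of degree $d$ with integral coefficients.

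Let $h\in H_k$ have slope at most $k/3$, and let $z_h$ be its $T$-eigenvalue. Apply (i) to $F=\psi_h$. This gives $|z_h|\le2^{-23/4}$ and, by Theorem \ref{thm:monomial}, $\|F\|_8\approx|F(0)|$. Inverting \eqref{eqn:moments}, we find
\[
 |G(z_h)|=|d!\,F(d)/F(0)|\le k^{O(1)}2^{-9d}.
\]

Split $S_k$ into the pieces with slopes in unit subintervals of $[0,k/3]$, and the piece with slopes above $k/3$. By Theorem \ref{thm:slopes}, each piece has dimension at most $\LL$ and a projector of norm at most $2^{\sqrt k\LL}$. We show in the next step that $\|T\|_8\le1$. By the Cayley--Hamilton theorem, $G(T)^d$ then has norm at most $(k^{O(1)}2^{-9d})^{d-\LL}$ on each piece except the last. Let $\mathcal G$ be the product of $G^d$ and the characteristic polynomial of $T$ on the last piece. It is monic and integral, of degree $N=d^2+O(\LL)$, and
\begin{equation}\label{eqn:G}
 \|\mathcal G(T)\|_8\le2^{-9N+\sqrt k\LL}\quad\text{on }S_k .
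\end{equation}

\subsubsection{Proof of \textup{(ii)} on $\Gamma(2)$}
Extend the Gauss norm on $|\lambda|=1$ to an algebraic closure of $\mathbb C_2(\lambda)$. With $u=1-2w$, the first equation of \eqref{eqn:cubic} reads $1-2w=\lambda w(2-3w)^3$. So $|w|=1$, and both $\sa(3z)/\sa(z)$ and $\scc(3z)/\scc(z)$ are congruent to $1$ modulo $4$. Identify a form $F$ with the polynomial $\phi=F/\sa^{k/2}$. By iteration, any integral polynomial in $T$ acts by
\begin{equation}\label{eqn:local}
 \phi\mapsto\sum_j\mu_j\,\phi(\lambda_j),\qquad|\mu_j|\le1,\quad|\lambda_j-\lambda|\le1/4,
\end{equation}
with $\mu_j,\lambda_j$ independent of $\phi$. In particular $\|T\|_8\le1$.

Let $\xi=256\Delta/E_4^3=\lambda^2(1-\lambda)^2/(1-\lambda+\lambda^2)^3$. Reducing modulo $2$, we see that $\xi$ and $d\xi/d\lambda$ have norm one. Let $\phi_1$ correspond to a multiple of $w_1$ of norm one. If $\|F\|_8\le1$, then by inversion of power series
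\[
 \phi(\lambda')=\phi_1(\lambda')\sum_{r\ge0}x_r\big(\xi(\lambda')-\xi(\lambda)\big)^r\qquad(|\lambda'-\lambda|<1),
\]
with $x_r\in\mathbb C_2(\lambda)$ and $|x_r|\le1$. Insert this in the formula \eqref{eqn:local} for $\mathcal G(T)$. The terms with $r>5N$ contribute at most $2^{-10N}$. The others give an integral combination of the functions $\mathcal G(T)(\phi_1\xi^i)$ with $i\le5N$. Since $N\asymp k^{3/4}$, each $\phi_1\xi^i$ corresponds to an element of $S_k$ of norm one. Hence \eqref{eqn:G} holds on all of $M_k(\Gamma(2))$.

Finally, for $n=iN+j\le k$ with $0\le j<N$, take $G_n(z)=\mathcal G(z)^iz^j$. Then
\[
 \log_2\|G_n(T)\|_8\le-9n+9N+(k/N)\sqrt k\LL\le-9n+k^{3/4}\LL .
\]
This completes the proof of Theorem \ref{thm:T3}. \qed

\end{document}
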